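# Error estimate of laws for binary collision Monte Carlo methods for the Landau–Coulomb equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The methods of Takizuka–Abe and Nanbu simulate Coulomb collisions by pairing $N$ particles at random and rotating the relative velocity of each pair. We prove that they converge to the spatially homogeneous Landau equation, with no cutoff of the Coulomb singularity and no relation between $N$ and the time step $\tau$. First, Bernstein type estimates for the logarithmic density give the pointwise local error of one collision. Second, we view the methods as random splittings and estimate the law averaged over the pairings. For smooth data with tails of Maxwellian type, the relative entropy of the $N$-particle law with respect to the tensorized solution is $O(1+N\tau^2)$ on bounded time intervals. Each marginal therefore has total variation error $O(N^{-1/2}+\tau)$. Lastly, letting $\tau\to0$, we obtain entropic propagation of chaos with the optimal rate for Kac's particle system with Coulomb interaction.

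## 1 Introduction

Coulomb collisions govern relaxation and transport in fusion devices, laser plasmas and the solar wind. For a spatially homogeneous plasma of one species, the velocity density solves the Landau equation
$$
\partial_tf(v)=\nabla_v\cdot\int_{\mathbb R^3}a(v-w)\big(f(w)\nabla f(v)-f(v)\nabla f(w)\big)\,dw,
\qquad a(z)=\frac1{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big). \tag{1.1}
$$
Particle codes usually treat (1.1) by the binary collision methods of Takizuka and Abe [26] and Nanbu [22]. In each time step, the particles are matched at random and every relative velocity is turned by a random angle. A step costs $O(N)$ operations and conserves momentum and energy exactly.

The theory of these methods has mostly concerned consistency. Bobylev and Nanbu [1] derived them from a formal approximation of the collision operator. Bobylev and Potapenko [2] bounded the error of that approximation by $O(\sqrt\tau)$, and the dependence on $N$ and $\tau$ was studied numerically in [27]. Du and Li [8] proved a relative entropy rate for a randomly paired particle system with *regular* interaction kernels, and a variant based on spherical Brownian motion was proposed in [9]. To our knowledge, convergence of the particle laws to the solution of (1.1) has remained open, as has the order in $\tau$.

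A related question, going back to Kac [18], concerns the particle system in continuous time [21]. Rates of propagation of chaos are known for Maxwellian molecules [4, 6] and hard potentials [12]. Moderately soft potentials were treated for a different particle system in [13]. After Guillen and Silvestre [14] proved global regularity for (1.1), Feng and Wang [10] and Tabary [25] established propagation of chaos in the Coulomb case. Their results are qualitative, and we know of no rate in that case.

Our starting point is the analysis of a random splitting Langevin sampler by Li, Wang and Wang [20]. They compare the law *averaged over the random splitting* with the exact solution in relative entropy. Averaging removes the leading error, and the remainder is bounded pointwise through Bernstein estimates for the logarithmic density. A binary collision method is also a random splitting, of a sum of pair operators into perfect matchings. Heuristically, a fixed matching creates correlations of entropy $N\tau^2$ in each step, which suggests only order $\sqrt\tau$ for the marginals. Averaging over the matchings restores first order. For regular drift interactions, such a gain was proved for the random batch method in [16].

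Our main result, Theorem 4.1, is that for independent initial particles the law $F^n$ after $n$ steps satisfies
$$
\mathcal H\big(F^n\,\|\,f(n\tau)^{\otimes N}\big)\le C(T)\,(1+N\tau^2),\qquad n\tau\le T .
$$
The obstacle is a remainder of size $|v_i-v_j|^{-1}$ with no sign. It has no exponential moments, so the large deviation estimates of the usual relative entropy method [17] do not apply. We use two observations to handle it. The singular part is a spherical harmonic of degree two, and a martingale correction cancels it at a bounded cost. Moreover, a collision preserves the midpoint and the distance of the two velocities. The correction can therefore be switched on only when the pair lies in a crowded ball, and the entropy controls the probability of this event.

Section 2 describes the methods and proves the estimates for the logarithmic density. Section 3 treats one colliding pair, and Section 4 proves the finite time bound. Section 5 gives the consequences for observables, Kac's system and long times.

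## 2 Setup and some basic results

### 2.1 The binary collision Monte Carlo

For two distinct velocities, write
$$
c=\frac{v+w}2,\qquad r=|v-w|,\qquad \sigma=\frac{v-w}{r}\in\mathbb S^2,\qquad dv\,dw=r^2\,dc\,dr\,d\sigma .
$$
Introduce the pair operator
$$
\mathcal L=(\nabla_v-\nabla_w)\cdot\big(a(v-w)(\nabla_v-\nabla_w)\big)=4r^{-3}\Delta_\sigma .
$$
For a Schwartz function $f$, the flux $a(\nabla_v-\nabla_w)(f\otimes f)$ is bounded and has gradient $O(1/r)$ near the diagonal. Hence (1.1) reads
$$
\partial_tf(v)=\int\mathcal L(f\otimes f)(v,w)\,dw. \tag{2.1}
$$

A method is specified by random angles $\Theta_s\in[0,\pi]$ whose laws depend measurably on $s>0$.

**Algorithm 1.** Fix an even number $N$, a step $\tau>0$ and initial velocities $V_1,\dots,V_N$. Repeat the following with fresh randomness.

1. Draw a uniform perfect matching $\pi$ of $\{1,\dots,N\}$.
2. Independently for each pair of $\pi$, with coordinates $(c,r,\sigma)$, set $s=4\tau/r^3$. Draw $\Theta_s$ and an independent uniform unit vector $\nu\perp\sigma$.
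3. Replace the two velocities by $c\pm r\sigma'/2$, where $\sigma'=\sigma\cos\Theta_s+\nu\sin\Theta_s$.

Let $\mathcal T_s\xi(\sigma)=\mathbb E\,\xi(\sigma')$, and let $K$ be the operator on functions of $(v,w)$ that acts on $\sigma$ as $\mathcal T_{4\tau/r^3}$. It is a Markov operator, symmetric with respect to Lebesgue measure. It commutes with exchanging $v$ and $w$, and with multiplication by functions of $(c,r)$. The joint density evolves by
$$
F^{n+1}=\mathcal S_NF^n,\qquad \mathcal S_N=\mathbb E_\pi\prod_{\{i,j\}\in\pi}K_{ij}.
$$

We write $\mathcal H(P\|Q)=\int P\log(P/Q)$. Besides convexity, lower semicontinuity, data processing and Pinsker's inequality, we use
$$
\mathbb E_PX\le\mathcal H(P\|Q)+\log\mathbb E_Qe^X. \tag{2.2}
$$
If $\mathbb E_Qe^{|X|}\le C$, then $\log\mathbb E_Qe^{\eta(X-\mathbb E_QX)}\le C'\eta^2$ for $0<\eta\le1/2$. Optimizing (2.2) in $\eta$ gives, as in [3],
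$$
\mathbb E_PX\le\mathbb E_QX+C''\big(\mathcal H(P\|Q)+\mathcal H(P\|Q)^{1/2}\big). \tag{2.3}
$$

Let $P$ be a symmetric density on $\mathbb R^{3m}$ with marginals $P_j$, and let $g$ be a density on $\mathbb R^3$. By the chain rule, $H=\mathcal H(P\|g^{\otimes m})$ is the sum of the nonnegative numbers
$$
\delta_j=\mathbb E_P\,\mathcal H\big(\mathrm{Law}(V_j\mid V_1,\dots,V_{j-1})\,\|\,g\big).
$$
They are nondecreasing in $j$ by symmetry and convexity. Thus
$$
\mathcal H(P_j\|g^{\otimes j})\le\frac jmH,\qquad \delta_j\le\frac{H}{m-j+1}. \tag{2.4}
$$

### 2.2 Some assumptions and basic results

**Assumption 2.1.** There is $C_0$ such that, for all $s>0$,
$$
|\mathbb E(1-\cos\Theta_s)-2s|\le C_0s^2,\qquad \mathbb E\,e^{\Theta_s/\sqrt s}\le C_0 .
$$

The three methods mentioned above satisfy this assumption.

- For Takizuka–Abe, $\Theta_s=2\arctan|X|\le2|X|$ with $X\sim\mathcal N(0,s)$, and $1-\cos\Theta_s=2X^2/(1+X^2)$.
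- For Nanbu, $1-\cos\Theta_s$ has a truncated exponential density with mean $1-e^{-2s}$. This density is log-concave, so it has exponential tails on the scale $s$.
- For spherical Brownian motion, $\mathcal T_s=e^{s\Delta_\sigma}$ and $\mathbb E\cos\Theta_s=e^{-2s}$. The angle is stochastically dominated by the modulus of a planar Brownian motion at time $2s$.

**Lemma 2.1.** *Let $\xi\in C^4(\mathbb S^2)$, fix $\sigma$, and put $\xi_\nu(\theta)=\xi(\sigma\cos\theta+\nu\sin\theta)$. Suppose that $|\xi_\nu^{(j)}(\theta)|\le D_je^{\theta/(2\sqrt s)}$ for $j=2,4$, all $\nu$ and all $\theta\in[0,\pi]$. Then, at $\sigma$,*
$$
|\mathcal T_s\xi-\xi|\le CsD_2,\qquad |\mathcal T_s\xi-\xi-s\Delta_\sigma\xi|\le Cs^2(D_2+D_4).
$$

*Proof.* Expand $\xi_\nu(\Theta_s)$ by Taylor's formula. On averaging over $\nu$, the odd derivatives at zero vanish and $\xi_\nu''(0)$ becomes $\frac12\Delta_\sigma\xi$. Assumption 2.1 gives $\mathbb E[\Theta_s^je^{\Theta_s/(2\sqrt s)}]\le Cs^{j/2}$ for $j=2,4$. Since $|\theta^2-2(1-\cos\theta)|\le\theta^4/12$, it also gives $|\mathbb E\Theta_s^2-4s|\le Cs^2$. Both claims follow. ∎

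If $Y$ is a spherical harmonic of degree two, then $\Delta_\sigma Y=-6Y$. The Funk–Hecke formula and Lemma 2.1 give
$$
\mathcal T_sY=\lambda Y,\qquad \lambda=\lambda(s)=1-\tfrac32\mathbb E\sin^2\Theta_s\in[-\tfrac12,1],\qquad |\lambda-1+6s|\le Cs^2. \tag{2.5}
$$

**Assumption 2.2.** The initial probability density is $f_0=\exp(-\beta|v|^2/2+\ell_0)$, where $\beta>0$, $\ell_0$ is smooth, and each derivative of $\ell_0$ of order at least one is bounded.

No closeness to equilibrium is required. Examples include all finite mixtures of isotropic Maxwellians, with arbitrary drifts and temperatures. So is every smooth positive density that is Maxwellian outside a compact set. Anisotropic Gaussian tails are not covered.

Under Assumption 2.2, $f_0$ and each of its derivatives are $O(e^{-\beta|v|^2/4})$. We use the following known result.

**Proposition 2.1** ([14, 15, 11]). *For such data, (1.1) has a global smooth nonnegative solution that conserves mass, momentum and energy. For all $T,j,k$,*
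$$
\sup_{t\le T}\sup_v\,(1+|v|)^j|\nabla^kf(t,v)|<\infty .
$$

Global existence and Schwartz regularity at positive times are [14, Theorem 1.2]. The bounds up to $t=0$ come from the local theory in Gaussian weighted Sobolev spaces [15]. The two solutions agree by the uniqueness of bounded solutions [11].

Assumptions 2.1 and 2.2 are in force from now on. The constants $C$ and $\tau_0\in(0,1]$ depend only on $T$, $f_0$ and $C_0$.

**Theorem 2.1** (Estimates for the logarithmic density). *Let $\ell=\log f+\beta|v|^2/2$. On $[0,T]\times\mathbb R^3$,*
$$
C^{-1}f_0\le f\le Cf_0,\qquad \sum_{j=1}^4|\nabla^j\ell|\le C,\qquad |\partial_tf|+|\partial_t^2f|\le Cf_0 .
$$

*Proof.* With $\bar a=a*f$, equation (1.1) is $\partial_tf=\bar a:\nabla^2f+8\pi f^2$. Hence $\varrho=f/f_0$ solves
$$
\partial_t\varrho=\bar a:\nabla^2\varrho+B\cdot\nabla\varrho+\Gamma\varrho,\qquad\varrho(0)=1, \tag{2.6}
$$
where $B=2\bar a\nabla\log f_0$ and $\Gamma=\bar a:\nabla^2f_0/f_0+8\pi f$. The unbounded part $-\beta v$ of $\nabla\log f_0$ enters only through $\bar av$ and $v\cdot\bar av$. Since $a(z)z=0$,
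$$
\bar av=\int a(v-w)\,w\,f(w)\,dw,\qquad v\cdot\bar av=\int w\cdot a(v-w)w\,f(w)\,dw .
$$
Like $\bar a$, these are convolutions of $a\in L^1+L^\infty$ with Schwartz functions. Thus $\bar a,B,\Gamma$ and their time derivatives are bounded, together with all their velocity derivatives.

Regard (2.6) as a linear equation, and replace its diffusion matrix by $\bar a+\varepsilon I$. The resulting uniformly parabolic problem has a solution, still called $\varrho$, with bounded derivatives of all orders. The maximum principle gives $e^{-Ct}\le\varrho\le e^{Ct}$.

We now apply Bernstein's method. For an ordered tuple $I$ of indices, let $\varrho_I$ be the corresponding derivative. Fix $k$ and set
$$
Z=\sum_{|I|\le k}\varrho_I^2,\qquad D=\sum_{|I|\le k}\nabla\varrho_I\cdot\bar a\nabla\varrho_I,\qquad
\mathcal P=\partial_t-(\bar a+\varepsilon I):\nabla^2-B\cdot\nabla .
$$
In $\mathcal P\varrho_I$, the only terms with more than $|I|$ derivatives of $\varrho$ are $\partial_i\bar a:\nabla^2\varrho_J$ with $|J|=|I|-1$. Oleinik's inequality [24, Lemma 3.2.3] states that
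$$
(\partial_i\bar a:X)^2\le C\|\nabla^2\bar a\|_\infty\operatorname{tr}(X\bar aX)
$$
for a nonnegative matrix field $\bar a$ and a symmetric matrix $X$. These terms are therefore at most $C\sqrt D$ in absolute value, and
$$
\mathcal PZ\le C\sqrt{ZD}+CZ-2D\le CZ .
$$
Hence $Z\le e^{Ct}$, with $C$ depending on $k$ but not on $\varepsilon$.

Along a subsequence $\varepsilon\to0$, we obtain a solution of (2.6) with the same bounds. Both $f_0\varrho$ and $f$ are bounded classical solutions of $\partial_ty=\bar a:\nabla^2y+8\pi fy$ with datum $f_0$. They agree by the maximum principle. The first two claims follow, since $\ell=\ell_0+\log\varrho$. The last follows from (2.6) and its time derivative. ∎

## 3 Local error of a colliding pair

Fix $t,t+\tau\in[0,T]$ and abbreviate
$$
f=f(t),\qquad g=f(t+\tau),\qquad G=f\otimes f,\qquad q=\frac{KG}{g\otimes g}.
$$
The function $q$ compares the result of one collision with two independent samples from the exact solution.

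**Proposition 3.1.** *For $\tau\le\tau_0$, the following hold.*

*(i) We have $q\le C$ and*
$$
q(v,w)-1=\tau\big[\phi(v,w)+b(v)+b(w)\big],
$$
*where $|b|\le C\tau$, $\int bg=0$, and*
$$
\phi(v,w)=\phi(w,v),\qquad|\phi|\le C(1+r^{-1}),\qquad\int\phi(v,w)g(w)\,dw=0. \tag{3.1}
$$

*(ii) There is a bounded function $\psi(v,w)$ such that*
$$
\tilde q:=\frac{e^{-\psi}K(Ge^{K\psi})}{g\otimes g}\le1+C\tau .
$$

*Proof.* Put $s=4\tau/r^3$ and $u=\ell(v)+\ell(w)-2\ell(c)$. Since $|v|^2+|w|^2=2|c|^2+r^2/2$, the function $Ge^{-u}$ does not depend on $\sigma$. Hence $KG/G=e^{-u}Ke^u$. Theorem 2.1 gives $f/g=1+O(\tau)$. Write
$$
E=KG-G-\tau\mathcal LG .
$$

**Distant pairs.** Let $r>1$. Along a great circle, the $j$th derivative of $u$ is at most $Cr^j$ in absolute value for $1\le j\le4$. The $j$th derivative of $e^{u-u(\sigma)}$ at angle $\theta$ is then at most $Cr^je^{Cr\theta}$. Since $r\sqrt s\le2\sqrt\tau$, Lemma 2.1 applies with $D_j=Cr^j$ when $\tau_0$ is small. It gives
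$$
|KG/G-1|\le C\tau/r,\qquad |E|\le C\tau^2G. \tag{3.2}
$$

**Close pairs.** Let $r\le1$, and let $S(c)$ be the traceless part of $\nabla^2\ell(c)$. At fixed $c$, the function $u$ is even in $z=v-w$. Its Taylor polynomial of degree three is therefore $\frac14z\cdot\nabla^2\ell(c)z$. Thus
$$
u=\frac{r^2}{12}\Delta\ell(c)+Y+R,\qquad Y=\frac{r^2}4\,\sigma\cdot S(c)\sigma, \tag{3.3}
$$
where $u,Y=O(r^2)$ and $R=O(r^4)$ in $C^4(\mathbb S^2)$. The function $Y$ is a spherical harmonic of degree two.

It follows that $KG/G\le C$, and Lemma 2.1 gives $|KG/G-1|\le Csr^2\le C\tau/r$. Together with (3.2), this shows that for all $r>0$,
$$
q\le C,\qquad|q-1|\le C\tau(1+r^{-1}). \tag{3.4}
$$
For $r\le1$, the function $e^u-Y$ is a constant plus $O(r^4)$ in $C^4(\mathbb S^2)$. By Lemma 2.1 and (2.5),
$$
E=Ge^{-u}\big[(\lambda-1+6s)Y+O(s^2r^4)\big]. \tag{3.5}
$$

**The marginal error.** The bound $C\tau^2r^{-4}$ for the first term in (3.5) is not integrable in $w$, but the angular integration gains two powers of $r$. Fix $v$ and consider the traceless matrix
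$$
\Psi(z)=f(v-z)\,e^{-u(v,v-z)}\,S(v-z/2).
$$
By Proposition 2.1 and Theorem 2.1, it is bounded in $C^2(\{|z|\le1\})$, uniformly in $v$. Its constant Taylor term contributes nothing to $\int\sigma\cdot\Psi(r\sigma)\sigma\,d\sigma$, because it is traceless. Its linear term contributes nothing by parity. This integral is therefore $O(r^2)$. Since $\lambda$ depends only on $r$, (2.5) and (3.5) give
$$
\Big|\int_{r\le1}E\,dw\Big|\le Cf(v)\int_0^1\frac{\tau^2}{r^6}\,r^4\,r^2\,dr\le C\tau^2f(v).
$$
Combining this with (3.2), (2.1) and Theorem 2.1, we obtain
$$
\int KG\,dw=f+\tau\partial_tf+O(\tau^2)f=g\,\big(1+O(\tau^2)\big).
$$

Define $b(v)=\tau^{-1}\int(q(v,w)-1)g(w)\,dw$. Then $|b|\le C\tau$, and $\int bg=0$ because $K$ preserves mass. The function $\phi=\tau^{-1}(q-1)-b(v)-b(w)$ satisfies (3.1), by (3.4) and the symmetry of $q$. This proves (i).

**The correction.** For $r>1$, take $\psi=0$ and use (3.4). For $r\le1$, take
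$$
\psi=-\frac{Y}{1+\lambda},\qquad U=u+\lambda\psi .
$$
Since $1+\lambda\ge1/2$, both functions are $O(r^2)$ in $C^1(\mathbb S^2)$. We have $K\psi=\lambda\psi$ and $Y+\lambda\psi=-\psi$. By (3.3) and Lemma 2.1,
$$
KU-U=(1-\lambda)\psi+O(sr^4).
$$
Also $|U(\sigma')-U(\sigma)|\le Cr^2\Theta_s$, so
$$
e^{-U}Ke^U\le1+(KU-U)+Csr^4\le\exp\big((1-\lambda)\psi+Csr^4\big).
$$
Consequently,
$$
\frac{e^{-\psi}K(Ge^{K\psi})}G=e^{(\lambda-1)\psi}\,e^{-U}Ke^U\le e^{Csr^4}=e^{4C\tau r}.
$$
Multiplying by $G/(g\otimes g)=1+O(\tau)$ proves (ii). ∎

## 4 Finite time error estimate

**Theorem 4.1.** *Suppose Assumptions 2.1 and 2.2 hold, and let $T>0$. There are $C$ and $\tau_0>0$ such that, for every even $N$, every $\tau\le\tau_0$ and every symmetric initial density $F^0$,*
$$
\mathcal H\big(F^n\,\|\,f(n\tau)^{\otimes N}\big)\le C\Big(\mathcal H\big(F^0\,\|\,f_0^{\otimes N}\big)+1+N\tau^2\Big),\qquad n\tau\le T .
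$$

We estimate one time step by adding the colliding pairs one at a time. After each addition we symmetrize, which forgets the pairing. This is where the average over the random splitting is used.

### 4.1 The entropy cost of one more pair

Keep the notation of Section 3. Let $F$ be a symmetric density on $\mathbb R^{3N}$ with $\mathcal H(F\|f^{\otimes N})<\infty$. For even $m\le N$, set
$$
F_m'=\mathcal S_mF_m,\qquad H_m=\mathcal H(F_m\|f^{\otimes m}),\qquad H_m'=\mathcal H(F_m'\|g^{\otimes m}),
$$
with $H_0=H_0'=0$. Thus $F_m'$ is obtained by matching the first $m$ particles among themselves. In general it is not a marginal of $F'_N$.

The ratio $\mathcal S_mf^{\otimes m}/g^{\otimes m}$ is an average of products of $m/2$ values of $q$. Since $q\le C$, data processing gives $H_m'\le H_m+Cm<\infty$.

Call a measurable function $\chi:\mathbb R^{3m}\to\{0,1\}$ *admissible* if it depends on $(v_1,v_2)$ only through their midpoint and distance. It may depend arbitrarily on the other velocities.

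**Lemma 4.1.** *For every admissible $\chi$,*
$$
H_m'-H_{m-2}'\le H_m-H_{m-2}+\int F_m'\big[(1-\chi)\,q(v_1,v_2)+\chi\,\tilde q(v_1,v_2)-1\big].
$$

*Proof.* Start from $F_m$ and apply $\mathcal S_{m-2}$ to the particles $3,\dots,m$. Call the resulting density $Q$, and put $\mathcal G=G\otimes g^{\otimes(m-2)}$. The marginal of $Q$ on the last $m-2$ particles is $F'_{m-2}$. The conditional law of the first pair given their new velocities is an average of its conditional laws given their old velocities. The chain rule and convexity yield
$$
\mathcal H(Q\|\mathcal G)\le H_{m-2}'+H_m-H_{m-2}. \tag{4.1}
$$

Let $V\sim Q$, and obtain $V'$ by colliding the first pair. Since $F_m$ is symmetric, a symmetric function has the same expectation after every matching. In particular,
$$
\mathbb E\log\frac{F_m'}{g^{\otimes m}}(V')=H_m' .
$$
Put $\zeta=\chi\,\psi(v_1,v_2)$ and
$$
X=\frac{F_m'}{g^{\otimes m}}(V')\,\frac{\mathcal G}{Q}(V)\,\exp\big(K_{12}\zeta(V)-\zeta(V')\big).
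$$
The exponent is bounded and has mean zero. Therefore
$$
H_m'-\mathcal H(Q\|\mathcal G)=\mathbb E\log X\le\mathbb EX-1. \tag{4.2}
$$

The measure $dV\,K_{12}(V,dV')$ is symmetric in $(V,V')$, and $K_{12}$ commutes with multiplication by $\chi$. Cancelling $Q$ and dropping the restriction to $\{Q>0\}$, we get
$$
\mathbb EX\le\int\frac{F_m'}{g^{\otimes m}}\,e^{-\zeta}\,K_{12}\big(\mathcal Ge^{K_{12}\zeta}\big)=\int F_m'\big[(1-\chi)q+\chi\tilde q\big].
$$
Combine this with (4.1) and (4.2). ∎

### 4.2 A law of large numbers for the singular remainder

The next lemma chooses the cutoff. Conditioning one particle on several others, as we do in its proof, is a device of Lacker's entropy hierarchy [19].

**Lemma 4.2.** *Let $g$ be a bounded density on $\mathbb R^3$, let $\phi$ satisfy (3.1), and let $C_1\ge0$. For every even $m\ge2$, there is an admissible $\chi$ with the following property. Put $\Xi=(1-\chi)\phi(v_1,v_2)+C_1\chi$. For every symmetric density $P$ on $\mathbb R^{3m}$,*
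$$
\mathbb E_P\,\Xi\le C\Big(\frac{H+\sqrt H}m+m^{-3/2}\Big),\qquad H=\mathcal H(P\|g^{\otimes m}).
$$
*The constant depends only on $\|g\|_\infty$, $C_1$ and the constant in (3.1).*

*Proof.* Let $l=m/2+1$. For $2\le j\le l$, let $c_j$ and $r_j$ be the midpoint and distance of $v_1,v_j$. Define
$$
n_j=\#\{k\le l:\ |v_k-c_j|\le2r_j\},\qquad\chi_j=\mathbf 1\{n_j>A\,l\,r_j^{4/3}\},\qquad\chi=\chi_2,
$$
where $A\ge1$ is a large constant depending only on $\|g\|_\infty$. The particles $1$ and $2$ are always counted in $n_2$, so $\chi$ is admissible.

**Step 1: two deterministic bounds.** Order $v_2,\dots,v_l$ by their distance from $v_1$. The ball defining $n_j$ contains the ball of radius $r_j$ about $v_1$. If $v_j$ has rank $i$, then $n_j\ge i$, so $\chi_j=0$ forces $r_j\ge(i/(Al))^{3/4}$. Summing over $i$ gives
$$
\frac1{l-1}\sum_{j=2}^l(1-\chi_j)|\phi(v_1,v_j)|\le C. \tag{4.3}
$$

Next, set
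$$
W(v)=\frac1{l-1}\sum_{j=2}^l|v-v_j|^{-4/3},\qquad\bar W=|\cdot|^{-4/3}*g,\qquad\mathcal B=\{v:W(v)\ge A/9\}.
$$
The set $\mathcal B$ depends only on $v_2,\dots,v_l$. If $\chi_j=1$, then at least $n_j-1\ge n_j/2$ of these points lie within $3r_j$ of $v_1$. Hence $W(v_1)\ge A/(2\cdot3^{4/3})\ge A/9$. In other words,
$$
v_1\notin\mathcal B\quad\Longrightarrow\quad\chi_j=0\ \text{ for all }j. \tag{4.4}
$$
We take $A\ge9(1+\|\bar W\|_\infty)$, so that $W-\bar W\ge1$ on $\mathcal B$.

**Step 2: a first bound.** We claim that
$$
|\mathbb E_P\,\Xi|\le C_2\,\frac{H+1}m. \tag{4.5}
$$
Let $\Phi(v)=\frac1{l-1}\sum_{j=2}^l\phi(v,V_j)$, and let $\mu$ be the conditional law of $V_1$ given $V_2,\dots,V_l$ under $P$. By symmetry, we may average $\Xi$ over the partner $j$ of the first particle. Then (4.3) and (4.4) give
$$
|\mathbb E_P\,\Xi|\le\mathbb E_P\Big|\int_{\mathcal B^c}\Phi\,d\mu\Big|+C\,\mathbb E_P\,\mu(\mathcal B).
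$$

Put
$$
Z=\|\Phi\|_{L^2(g)}^2+\|W-\bar W\|_{L^2(g)}^2 .
$$
Then $\int_{\mathcal B}g\le Z$. Since $\int\Phi g=0$, the Cauchy–Schwarz inequality gives $|\int_{\mathcal B^c}\Phi g|=|\int_{\mathcal B}\Phi g|\le Z$. On $\mathcal B^c$ we have $|\Phi|\le C(1+W)\le C$. For any $\xi$ with $|\xi|\le C$, (2.2) implies
$$
\int\xi\,d\mu\le\mathcal H(\mu\|g)+\int\xi g+C\int\xi^2g .
$$
Applying this to $\xi=\pm\Phi\mathbf 1_{\mathcal B^c}$ and $\xi=\mathbf 1_{\mathcal B}$, we obtain
$$
|\mathbb E_P\,\Xi|\le C\,\mathbb E_P\,\mathcal H(\mu\|g)+C\,\mathbb E_PZ .
$$
The first expectation is $\delta_l\le2H/m$, by (2.4).

For the second, note that $\sqrt Z$ is the norm in $L^2(g)\oplus L^2(g)$ of the average of the $m/2$ vectors
$$
\big(\phi(\cdot,V_j),\ |\cdot-V_j|^{-4/3}-\bar W\big).
$$
Their norms are uniformly bounded, because $|z|^{-8/3}$ is locally integrable in $\mathbb R^3$. Under $g^{\otimes m}$ they are independent and centered. Hence $\sqrt Z$ has mean at most $Cm^{-1/2}$, and changing one velocity changes it by at most $C/m$. McDiarmid's inequality gives $\mathbb E_{g^{\otimes m}}e^{mZ/C}\le C$. By (2.2), $\mathbb E_PZ\le C(H+1)/m$, which proves (4.5).

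**Step 3: centering.** Let $X$ be $m/C_2$ times the symmetrization of $\Xi$ over all $m$ particles. It is bounded for fixed $m$. Apply (4.5) to the symmetric densities proportional to $e^{\pm X}g^{\otimes m}$, for which (2.2) is an equality. This gives $\mathbb E_{g^{\otimes m}}e^{\pm X}\le e$. By (2.3),
$$
\mathbb E_P\,\Xi\le\mathbb E_{g^{\otimes m}}\Xi+C\,\frac{H+\sqrt H}m .
$$

It remains to bound the mean under $g^{\otimes m}$. Write $r=r_2$. If $r>1$, then $\chi=0$. Given $V_1,V_2$, the variable $n_2-2$ is binomial with mean at most $Clr^3$. For $r\le1$ and $A$ large enough, the exponential Markov inequality gives
$$
\mathbb P(\chi=1\mid V_1,V_2)\le\exp\big(2+Clr^3-Alr^{4/3}\big)\le e^2e^{-lr^{4/3}}.
$$
Since $\phi$ has mean zero under $g\otimes g$,
$$
\mathbb E_{g^{\otimes m}}\Xi=\mathbb E_{g^{\otimes m}}\big[\chi(C_1-\phi)\big]\le C\int_0^1r^{-1}e^{-lr^{4/3}}r^2\,dr\le Cm^{-3/2}.\qquad∎
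$$

### 4.3 Proof of Theorem 4.1

We may assume that the initial entropy is finite. Consider one step, in the notation of Section 4.1. By Proposition 3.1, there is $C_1$ such that, for every admissible $\chi$,
$$
(1-\chi)q+\chi\tilde q-1\le\tau\big[(1-\chi)\phi+C_1\chi+b(v_1)+b(v_2)\big].
$$
Since $\int bg=0$ and $|b|\le C\tau$, Pinsker's inequality and (2.4) give
$$
\int F_m'\,b(v_1)\le C\tau\sqrt{H_m'/m}\le C\big(\tau^2+H_m'/m\big).
$$
Lemma 4.1, together with Lemma 4.2 for $P=F_m'$, now yields
$$
H_m'-H_{m-2}'\le H_m-H_{m-2}+C\tau\Big(\frac{H_m'+\sqrt{H_m'}}m+m^{-3/2}+\tau^2\Big). \tag{4.6}
$$

Let $x$ be the maximum of $H_m'\sqrt{N/m}$ over even $m\in[2,N]$, and put $y_m=x\sqrt{m/N}$. For even $j\le m$ we have $H'_j\le y_m\sqrt{j/m}$. Therefore
$$
\sum_{j\le m}\frac{H_j'}j\le2y_m,\qquad\sum_{j\le m}\frac{\sqrt{H_j'}}j\le4\sqrt{y_m}\le2+2y_m .
$$
Summing (4.6) and using (2.4), we find
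$$
H_m'\le\frac mNH_N+C\tau\big(y_m+1+m\tau^2\big). \tag{4.7}
$$
Multiply by $\sqrt{N/m}$ and take the maximum over $m$. This gives
$$
x\le H_N+C\tau\big(x+\sqrt N+N\tau^2\big).
$$
Now $x$ is finite and $\tau\sqrt N\le1+N\tau^2$. For small $\tau_0$, we conclude that $x\le C(H_N+1+N\tau^2)$. Inserting this into (4.7) with $m=N$ gives
$$
\mathcal H(\mathcal S_NF\,\|\,g^{\otimes N})\le(1+C\tau)\,\mathcal H(F\,\|\,f^{\otimes N})+C\tau(1+N\tau^2).
$$
The constants are uniform in $t$. The discrete Grönwall inequality finishes the proof. ∎

## 5 Simulation errors and propagation of chaos

In this section, $F^0=f_0^{\otimes N}$.

**Corollary 5.1.** *For $\tau\le\tau_0$, $n\tau\le T$, $k\le N$ and every bounded measurable $\xi$,*
$$
\|F_k^n-f(n\tau)^{\otimes k}\|_{L^1}\le C\sqrt k\,\big(N^{-1/2}+\tau\big),
$$
$$
\mathbb E\Big|\frac1N\sum_{i=1}^N\xi(V_i^n)-\int\xi f(n\tau)\Big|^2\le C\|\xi\|_\infty^2\big(N^{-1}+\tau^2\big).
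$$

*Proof.* The first bound follows from Theorem 4.1, (2.4) and Pinsker's inequality. For the second, let $\|\xi\|_\infty=1$ and call the squared deviation $Z$. Hoeffding's inequality gives $\mathbb Ee^{NZ/C}\le C$ under $f(n\tau)^{\otimes N}$. Apply (2.2) and Theorem 4.1. ∎

Kac's system for (1.1) has the master equation
$$
\partial_tF=\frac1{N-1}\sum_{i<j}\mathcal L_{ij}F .
$$
We take its variational solution $F(t)=e^{-t\mathcal A_N}F^0$. Here $\mathcal A_N$ is the self-adjoint operator on $L^2(\mathbb R^{3N})$ associated with the closed, densely defined form
$$
\mathcal D(F)=\frac1{N-1}\sum_{i<j}\big\|(-\mathcal L_{ij})^{1/2}F\big\|_{L^2}^2,
$$
whose domain consists of all $F$ for which the sum is finite.

**Theorem 5.1** (Kac's system with Coulomb interaction). *For every $T$ there is $C$ such that, for all even $N$,*
$$
\sup_{t\le T}\ \frac1N\,\mathcal H\big(F(t)\,\|\,f(t)^{\otimes N}\big)\le\frac CN .
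$$

*Proof.* Use the spherical Brownian motion method, for which $K_{ij}=e^{\tau\mathcal L_{ij}}$. The operators belonging to one matching commute. Hence $\mathcal S_N=\mathbb E_\pi e^{-\tau\mathcal A_\pi}$, where $\mathcal A_\pi=-\sum_{\{i,j\}\in\pi}\mathcal L_{ij}\ge0$.

Each pair belongs to $\pi$ with probability $1/(N-1)$. By the spectral theorem, the forms of $(I-\mathcal S_N)/\tau$ increase to $\mathcal D$ as $\tau\downarrow0$. An increasing family of closed nonnegative forms with a densely defined limit converges in the strong resolvent sense [23]. By Chernoff's theorem [7, Theorem 1.1], this convergence implies that $\mathcal S_N^{\,n}\to e^{-t\mathcal A_N}$ strongly when $\tau=t/n$ and $n\to\infty$.

Thus $F^n\to F(t)$ in $L^2$. The laws $F^n$ are tight by conservation of energy, so they also converge weakly as probability measures. Theorem 4.1 and lower semicontinuity give the claim. ∎

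**Remark 5.1.** The rate $1/N$ is optimal. The law of $\sum_i|V_i|^2$ does not change in time. Put $\varsigma_t^2=\operatorname{Var}_{f(t)}(|v|^2)$. Data processing, the central limit theorem and lower semicontinuity give
$$
\liminf_{N\to\infty}\mathcal H\big(F(t)\,\|\,f(t)^{\otimes N}\big)\ge\mathcal H\big(\mathcal N(0,\varsigma_0^2)\,\|\,\mathcal N(0,\varsigma_t^2)\big).
$$
The right side is positive whenever the fourth moment of $f(t)$ differs from that of $f_0$. We do not prove a corresponding lower bound in $\tau$.

Finally, relaxation to equilibrium extends the convergence to all times, though without a rate. Let $M$ be the Maxwellian with the mass, momentum and energy of $f_0$. For data with finite entropy and an exponential moment, $\mathcal H(f(t)\|M)\to0$ as $t\to\infty$ [5].

**Theorem 5.2.** *Fix $k$. As $N\to\infty$ and $\tau\to0$, at any relative speed,*
$$
\sup_{n\ge0}\|F_k^n-f(n\tau)^{\otimes k}\|_{L^1}\longrightarrow0 .
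$$

*Proof.* Given $\varepsilon>0$, choose $T$ such that $\mathcal H(f(t)\|M)\le\varepsilon$ for $t\ge T$. Put $n_0=\lceil T/\tau\rceil$ and $g=f(n_0\tau)$. Corollary 5.1 on $[0,T+1]$ handles $n\le n_0$. At step $n_0$,
$$
\frac1N\mathcal H(F^{n_0}\|M^{\otimes N})=\frac1N\mathcal H(F^{n_0}\|g^{\otimes N})+\mathcal H(g\|M)+\int(F_1^{n_0}-g)\log\frac gM .
$$
The first term on the right tends to zero by Theorem 4.1. So does the last, by (2.3) and (2.4), since $|\log(g/M)|\le C(1+|v|^2)$ and $g\le Ce^{-\beta|v|^2/4}$. The left side is therefore at most $\varepsilon+o(1)$.

The density $M^{\otimes N}$ is invariant under $\mathcal S_N$. By data processing, the same bound holds for every $n\ge n_0$. For these $n$, (2.4) and Pinsker's inequality give
$$
\|F_k^n-M^{\otimes k}\|_{L^1}+\|M^{\otimes k}-f(n\tau)^{\otimes k}\|_{L^1}\le2\sqrt{2k\varepsilon}+o(1),
$$
uniformly in $n$. Let $\varepsilon\to0$. ∎

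## References

1. A. V. Bobylev and K. Nanbu. Theory of collision algorithms for gases and plasmas based on the Boltzmann equation and the Landau–Fokker–Planck equation. *Phys. Rev. E* 61, 2000.
2. A. V. Bobylev and I. F. Potapenko. Monte Carlo methods and their analysis for Coulomb collisions in multicomponent plasmas. *J. Comput. Phys.* 246, 2013.
3. F. Bolley and C. Villani. Weighted Csiszár–Kullback–Pinsker inequalities and applications to transportation inequalities. *Ann. Fac. Sci. Toulouse Math.* 14, 2005.
4. K. Carrapatoso. Propagation of chaos for the spatially homogeneous Landau equation for Maxwellian molecules. *Kinet. Relat. Models* 9, 2016.
5. K. Carrapatoso, L. Desvillettes and L. He. Estimates for the large time behavior of the Landau equation in the Coulomb case. *Arch. Ration. Mech. Anal.* 224, 2017.
6. J. A. Carrillo, X. Feng, S. Guo, P.-E. Jabin and Z. Wang. Relative entropy method for particle approximation of the Landau equation for Maxwellian molecules. arXiv preprint, 2024.
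7. P. R. Chernoff. Product formulas, nonlinear semigroups, and addition of unbounded operators. *Mem. Amer. Math. Soc.* 140, 1974.
8. K. Du and L. Li. A collision-oriented interacting particle system for Landau-type equations and the molecular chaos. arXiv preprint, 2024.
9. K. Du, L. Li, Y. Xie and Y. Yu. A structure-preserving collisional particle method for the Landau kinetic equation. arXiv preprint, 2025.
10. X. Feng and Z. Wang. Kac's program for the Landau equation. arXiv preprint, 2025.
11. N. Fournier. Uniqueness of bounded solutions for the homogeneous Landau equation with a Coulomb potential. *Comm. Math. Phys.* 299, 2010.
12. N. Fournier and A. Guillin. From a Kac-like particle system to the Landau equation for hard potentials and Maxwell molecules. *Ann. Sci. Éc. Norm. Supér.* 50, 2017.
13. N. Fournier and M. Hauray. Propagation of chaos for the Landau equation with moderately soft potentials. *Ann. Probab.* 44, 2016.
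14. N. Guillen and L. Silvestre. The Landau equation does not blow up. *Acta Math.* 234, 2025.
15. C. Henderson, S. Snelson and A. Tarfulea. Local existence, lower mass bounds, and a new continuation criterion for the Landau equation. *J. Differential Equations* 266, 2019.
16. Z. Huang, S. Jin and L. Li. Mean field error estimate of the random batch method for large interacting particle system. *ESAIM Math. Model. Numer. Anal.* 59, 2025.
17. P.-E. Jabin and Z. Wang. Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels. *Invent. Math.* 214, 2018.
18. M. Kac. Foundations of kinetic theory. *Proc. Third Berkeley Symp. Math. Statist. Probab.*, vol. III, 1956.
19. D. Lacker. Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions. *Probab. Math. Phys.* 4, 2023.
20. L. Li, C. Wang and M. Wang. Ergodicity and error estimate of laws for a random splitting Langevin Monte Carlo. arXiv:2510.07676, 2025.
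21. E. Miot, M. Pulvirenti and C. Saffirio. On the Kac model for the Landau equation. *Kinet. Relat. Models* 4, 2011.
22. K. Nanbu. Theory of cumulative small-angle collisions in plasmas. *Phys. Rev. E* 55, 1997.
23. B. Simon. A canonical decomposition for quadratic forms with applications to monotone convergence theorems. *J. Funct. Anal.* 28, 1978.
24. D. W. Stroock and S. R. S. Varadhan. *Multidimensional Diffusion Processes*. Springer, 1979.
25. C. Tabary. Propagation of chaos for the Landau equation with very soft and Coulomb potentials. arXiv preprint, 2025.
26. T. Takizuka and H. Abe. A binary collision model for plasma simulation with a particle code. *J. Comput. Phys.* 25, 1977.
27. C. Wang, T. Lin, R. Caflisch, B. I. Cohen and A. M. Dimits. Particle simulation of Coulomb collisions: comparing the methods of Takizuka & Abe and Nanbu. *J. Comput. Phys.* 227, 2008.
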